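\documentclass[11pt,a4paper]{amsart}
\usepackage[margin=2.4cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cB}{\mathcal B}
\newcommand{\cS}{\mathcal S}
\newcommand{\cN}{\mathcal N}
\newcommand{\cG}{\mathcal G}
\newcommand{\LB}{\mathcal L^{\rm B}}
\newcommand{\capa}{\operatorname{cap}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\conn}[1]{\stackrel{#1}{\longleftrightarrow}}

\begin{document}

\title[An exact threshold for loop percolation in four dimensions]{An exact threshold and a conformally invariant phase for loop percolation in four dimensions}
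\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the random walk loop soup on $\Z^4$ with the loops below a fixed large diameter removed. We prove that its clusters undergo a phase transition at intensity exactly $2$, strictly below the percolation threshold. Up to and including intensity $2$, distinct macroscopic loops lie in distinct clusters in the scaling limit. On an interval above $2$, the clusters converge to a non-trivial, M\"obius invariant partition of the Brownian loop soup in $\R^4$, although Brownian loops there do not intersect, and the one-arm probability acquires an anomalous power. The proof follows the capacity of the cluster of a random walk from scale to scale, up to third order.
\end{abstract}
\maketitle

\section{Introduction}

The random walk loop soup, introduced by Lawler and Trujillo Ferreras \cite{LTF}, is a Poisson cloud of closed random walk trajectories. On $\Z^4$ it is constructed as follows. Give each closed nearest-neighbor path of length $l\ge2$ the weight $l^{-1}8^{-l}$, and let $\mu$ be the measure obtained by forgetting the starting point. The soup $\cL$ of intensity $\alpha>0$ is the Poisson point process with intensity measure $\alpha\mu$. In this normalization, $\alpha=1/2$ corresponds to the Gaussian free field. We write $\cL_{\ge r}$ for the loops of diameter at least $r$. Two loops belong to the same cluster if they are joined by a finite sequence of intersecting loops. An infinite cluster exists for large $\alpha$ and does not exist for small $\alpha$; see \cite{LJL,CS,Lupu}.

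The percolation of long trajectories is often governed by a Galton--Watson process. For finitary random interlacements \cite{Bowen}, this was made precise by Bi, Cai, Li, R\'ath and Zhang \cite{BCLRZ}. Suppose that on average $m(l)$ walks of length $l$ start from each vertex of $\Z^4$, and that the lengths are concentrated on one scale $T$. Their theorem says that, as $T\to\infty$, the threshold is asymptotically given by
\begin{equation}\label{eq:GW}
\frac{\pi^2}{8\log T}\sum_l l^2m(l)=1 .
\end{equation}
Here $\pi^2/(8\log T)$ is the capacity of a walk per unit length. The assumption of a single scale excludes the marginal case $m(l)\asymp l^{-3}$, in which all scales contribute equally. R\'ath and Rokob \cite{RR} single out this case as the most interesting one in dimension four, and the loop soup is its canonical example. For the loop soup, $\sum_{l\le T}l^2m(l)\sim4\alpha\pi^{-2}\log T$. So \eqref{eq:GW}, with the sum stopped at $T$, points to the value $\alpha=2$ at every scale. The purpose of this paper is to find out what happens at that value.

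We recall what is known in dimension four. Let $\Pi(n)$ be the probability that the cluster of the origin leaves the ball of radius $n$. Chang and Sapozhnikov \cite[Theorem 1.6]{CS} proved that $\Pi(n)\ge cn^{-2}(\log n)^{\epsilon(\alpha)}$, and conjectured an upper bound of the same form in the subcritical phase. Building on Gao \cite{Gao}, Vogel \cite{Vogel} proved $\Pi(n)\le Cn^{-2}(\log n)^2$ for small $\alpha$. As for scaling limits, the loops of the Brownian loop soup \cite{LW} form non-trivial clusters in dimensions two and three \cite{SW,JL}, but in $\R^4$ they are pairwise disjoint. Cai and Ding \cite{CD} showed that the critical clusters on the \emph{metric graph}, at $\alpha=1/2$, nevertheless converge to a non-trivial gluing of Brownian loops. That model is tied to the Gaussian free field, and it sits exactly at its percolation threshold.

To state the results we fix a notion of convergence. We identify loops with their ranges, and write $\LB$ for the Brownian loop soup of intensity $\alpha$ in $\R^4$. For an integer $D\ge1$, let $\LB_D$ be the finite set of its loops that have diameter at least $1/D$ and meet the ball of radius $D$ around the origin. Let $\cL_{n,D}$ be the set of $\gamma\in\cL$ for which $\gamma/n$ has these two properties. By the invariance principle for loop soups \cite{LTF,SS}, one can couple $\LB$ with copies of $\cL$, one for each $n$, as follows: for every $D$, with probability tending to one, there is a bijection from $n^{-1}\cL_{n,D}$ to $\LB_D$ which moves each loop by $o(1)$ in Hausdorff distance.

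\begin{definition}
The clusters of $\cL_{\ge r}$ \emph{converge} to a partition $\mathcal P$ of $\LB$ if, under such a coupling and for every $D$, the bijection carries the partition of $\cL_{n,D}$ into clusters to the restriction of $\mathcal P$ to $\LB_D$, with probability tending to one.
\end{definition}

Our main theorem identifies $\alpha=2$ as an exact transition point, and shows that it is not the percolation threshold.

\begin{theorem}\label{thm:main}
There exist $t_0>0$ and $r_0<\infty$ such that the following holds for every $r\ge r_0$.
\begin{enumerate}
\item[(i)] If $\alpha\le2+t_0$, all clusters of $\cL_{\ge r}$ are finite almost surely.
\item[(ii)] If $\alpha\le2$, the clusters converge to the partition of $\LB$ into single loops.
\item[(iii)] If $2<\alpha\le2+t_0$, the clusters converge to a partition $\mathcal P(\LB)$ which is a measurable function of $\LB$ and does not depend on $r$. Almost surely, all its classes are bounded and some contain more than one loop. For every M\"obius transformation $\Phi$ of $\R^4\cup\{\infty\}$, almost surely $\mathcal P(\Phi\LB)=\Phi\mathcal P(\LB)$.
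\end{enumerate}
\end{theorem}

The transition is also visible in the one-arm probability.

\begin{theorem}\label{thm:arm}
Let $r\ge r_0$ and $t=\alpha-2$. For the soup $\cL_{\ge r}$, as $n\to\infty$,
\begin{equation}\label{eq:arm}
\log\big(n^2\,\Pi(n)\big)=
\begin{cases}
\dfrac{\alpha}{2-\alpha}\log\log n+O(1),&0<\alpha<2;\\[2mm]
\dfrac2{\sqrt3}\sqrt{\log n}+O\big((\log n)^{1/4}\big),&\alpha=2;\\[2mm]
\Big(\dfrac t3+O(t^{3/2})\Big)\log n,&2<\alpha\le2+t_0.
\end{cases}
\end{equation}
In the first two lines the implicit constants depend on $\alpha$ and $r$. The third line holds with a universal constant for all $n\ge n(\alpha,r)$.
\end{theorem}

By monotonicity in $\alpha$ and $r$, we get a consequence for the soup with no loops removed.

\begin{corollary}\label{cor:full}
For the full soup $\cL$ with $\alpha>2$, there is $c(\alpha)>0$ such that $\Pi(n)\ge n^{-2+c(\alpha)}$ for all large $n$.
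\end{corollary}

\begin{remark}
The logarithmic upper bound conjectured in \cite{CS} thus fails on part of the subcritical phase of $\cL_{\ge r}$. For $\cL$ itself it can hold only if the percolation threshold is at most $2$, a question that we do not decide. The constants $t_0$ and $r_0$ are not explicit. The third line of \eqref{eq:arm} bounds the upper and lower one-arm exponents, and we do not prove that these are equal.
\end{remark}

Here is an outline of the proof. The quantity that we follow is the capacity of a random walk \emph{together with its cluster} in a cube of side $2^k$. After normalization we call it $h_k$. Up to a bounded factor, it is the probability that two independent walks through the cube are connected inside it. We show that, while $h_k$ is small,
\begin{equation}\label{eq:beta}
h_{k+1}-h_k\approx\beta(h_k)\log2,\qquad\text{where}\quad\beta(h):=2(\alpha-2)h^2-24h^3 .
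\end{equation}
For this we cut the cube into blocks and apply inclusion--exclusion to the set of blocks in which trajectories are allowed to touch. Pairs of blocks give the quadratic term. It weighs connections through one intermediate loop against connections that were counted twice, and it vanishes at the Galton--Watson value $\alpha=2$. The outcome is then decided by triples of blocks. At $\alpha=2$ their four contributions combine, by Heron's formula, into a negative multiple of the squared area of the triangle spanned by the blocks. Hence $h_k\to0$ for $\alpha\le2$, while for $\alpha$ slightly above $2$ the sequence is trapped near $(\alpha-2)/12$.

At that point $\beta'<0$. We deduce that two distinct clusters approach the same small ball with an exponent strictly larger than $4$. So there are no pivotal locations in the limit. This allows us to delete all microscopic loops and put a sparse Poisson cloud of balls in their place, without changing which macroscopic loops are connected. The new model makes sense in the continuum, and Theorem \ref{thm:main}(iii) follows.

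Several ideas come from earlier work. The use of an intersection probability as a running coupling constant goes back to Aizenman \cite{Aiz} and to Felder and Fr\"ohlich \cite{FF}. The growth of capacity by attaching trajectories scale by scale appears in \cite{CS,RR,Vogel}. Our cutting of loops at their visits to separated sets follows \cite{CS}, and the recursion in Lemma \ref{le:rec}(b) is of the type used by Gao \cite{Gao}. In physics, a small fixed point created by a nearly vanishing quadratic term is known as a Banks--Zaks fixed point \cite{BZ}. As a check, which the proof does not use, $\beta$ agrees with the formal two-loop flow of the $MN$ model \cite{PV} for a single copy of a field with $2\alpha$ components and couplings $u=-v=6h$.

Section 2 contains notation and basic estimates, whose proofs are given in the appendix. Section 3 states the precise form of \eqref{eq:beta} (Proposition \ref{pr:step}) and derives Theorem \ref{thm:arm} from it. Section 4 proves Theorem \ref{thm:main}, and Section 5 proves Proposition \ref{pr:step}.

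\section{Notations and Preliminaries}

We write $|\cdot|$ for the Euclidean norm and $B(x,R)$ for the set of vertices within distance $R$ of $x$. Let $Q_k=[0,2^k)^4\cap\Z^4$. A \emph{$k$-cube} is a translate of $Q_k$ by an element of $2^k\Z^4$. Throughout, $0<\alpha\le3$ and $t=\alpha-2$. The constants $c,C$ and those in $O(\cdot)$ are universal unless a dependence is indicated.

\medskip
\textbf{Potential theory:} Let $P^x$ be the law of simple random walk from $x$. For finite $A$, let $e_A$ be its equilibrium measure and $\capa(A)$ its capacity, so that $\capa(B(x,R))\asymp R^2$ for $R\ge1/2$. Put $a=2/\pi^2$. If $A\subset B(x,R)$, $R\ge1$ and $|y-x|\ge CR$, then
\begin{equation}\label{eq:harm}
P^y[\text{the walk first enters $A$ at }u]=a|y-x|^{-2}e_A(u)\big(1+O(R/|y-x|)\big);
\end{equation}
see \cite[Theorem 4.3.1 and Section 6.5]{LL}. The range of a walk of $T$ steps has mean capacity $O(T/\log T)$ \cite{ASS}.

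Let $\nu$ be the interlacement measure on doubly infinite paths modulo time shift \cite{Szn}. The paths that hit a finite set $A$ have mass $\capa(A)$. From their entrance into $A$ they are simple random walks with initial measure $e_A$. Hence the part between the first and last visits to $A$ equals a given path of length $l$ from $u$ to $v$ with mass $e_A(u)8^{-l}e_A(v)$. The letters $w,w_1,w_2$ always denote paths integrated against $\nu$, and we call them \emph{walks}.

\medskip
\textbf{Visiting several places:} Given a scale $s$, put $\bar\nu=s^{-2}\nu$ and $\phi(y)=(1\vee|y|/s)^{-2}$. For a set $I$ of $n\ge1$ points, define
\[
T^-(I)=\sum\prod_{i=1}^{n-1}\phi(y_{i+1}-y_i),\qquad T^\circ(I)=\sum\phi(y_1-y_n)\prod_{i=1}^{n-1}\phi(y_{i+1}-y_i),
\]
where the sums are over all orderings $y_1,\dots,y_n$ of $I$. Since $\phi(x)\phi(y)\le4\phi(x+y)$, both quantities satisfy
\begin{equation}\label{eq:Tmon}
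T(I)\le C(|I|,|I'|)\,T(I')\quad\text{if every point of $I'$ is within distance $500s$ of }I.
\end{equation}

A \emph{test at $y$} is a condition on a set $\gamma$ of the form $\gamma\cap A\in\mathcal E$, with domain $A\subset B(y,200s)$, of one of the following two kinds. Either $\mathcal E$ consists of all nonempty subsets of $A$. Or $\diam A\le c_0s$, and $\mathcal E$ is a family of nonempty sets such that $E\cup E'\in\mathcal E$ implies $E\in\mathcal E$ or $E'\in\mathcal E$. Note that any union of conditions of the form ``$\gamma$ hits $A'$ and avoids $A''$'' has this last property.

\begin{lemma}\label{le:test}
There is $c_0>0$ such that the following holds for $s\ge C$. Consider one test at each point of a finite nonempty set $I$, with domains at mutual distance at least $s$. Let $\sigma$ be the product over these tests of $\bar\nu[w\text{ passes the test}]$. Then
\[
\bar\nu[w\text{ passes all tests}]\le C(|I|)\,T^-(I)\,\sigma,\qquad
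\mu[\diam\gamma\ge s,\ \gamma\text{ passes all tests}]\le C(|I|)\,T^\circ(I)\,\sigma .
\]
\end{lemma}

\medskip
\textbf{Soups and chains:} A \emph{soup of level $j_0$} is the union of $\cL_{\ge2^{j_0}}$ and an independent, translation invariant, locally finite Poisson process of subsets of $\Z^4$ of diameter less than $2^{j_0}$. We always take $j_0$ larger than a universal constant, and write $\PP$ for the law of the soup. Our constants do not depend on the soup.

An \emph{object} is a member of the soup, or a walk or ball that has been added to it. Repeated copies count as distinct objects. A \emph{chain} is a sequence of distinct objects $\gamma_0,\dots,\gamma_l$, together with vertices $x_i\in\gamma_{i-1}\cap\gamma_i$ called its \emph{contacts}. We write $\gamma\conn{\Lambda}\gamma'$ if there is a chain from $\gamma$ to $\gamma'$ with all contacts in $\Lambda$.

Fix $R\ge1/2$ and put $o_x=B(x,R)$, so that $o_x=\{x\}$ when $R=1/2$. For finite $\Lambda$, define
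\begin{align*}
F(\Lambda)&=(\nu^{\otimes2}\otimes\PP)\big[w_1\conn{\Lambda}w_2\big],\\
Z(\Lambda)&=R^{-2}\sum_{x}(\nu\otimes\PP)\big[w_1\conn{\Lambda}\{x\}\text{ after $o_x$ is added}\big],\\
Y(\Lambda)&=R^{-4}\sum_{x}(\nu^{\otimes2}\otimes\PP)\big[w_1\conn{\Lambda}w_2\text{ after $o_x$ is added, but not before}\big].
\end{align*}
Integrating out $w_2$ shows that $F(\Lambda)$ is the integrated capacity of the cluster of $w_1$ in $\Lambda$. For $X\in\{F,Z,Y\}$, put
\[
X_k=X(Q_k)/|Q_k|,\qquad\text{and}\qquad h_k=\pi^2a^2F_k .
\]
Only $x\in\Lambda$ contribute to $Z(\Lambda)$. So $Z$ is superadditive, and $Z_k$ is nondecreasing in $k$.

\medskip
\textbf{Hubs:} Fix $j\ge j_0$ and $s=2^j$. An object is \emph{big} if its diameter is at least $s$, and \emph{small} otherwise. Two objects are \emph{linked in $\Lambda$} if there is a chain between them with contacts in $\Lambda$ whose intermediate objects, if any, are small members of the soup. Let $[x]$ be the point of $s\Z^4$ with $x\in[x]+Q_j$. A point $y\in s\Z^4$ is a \emph{hub} if one of the following holds.
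\begin{enumerate}
\item[(H1)] Two distinct big objects are linked in $y+[-16s,16s)^4$.
\item[(H2)] Some chain of small members of the soup, each meeting $B(y,10s)$, meets both $B(y,2s)$ and $B(y,10s)^c$.
\end{enumerate}
Let $p_j$ be the probability of (H2), and put
\[
\theta_j=p_j+(\bar\nu^{\otimes2}\otimes\PP)\big[w_1,w_2\text{ are linked in }[-16s,16s)^4\big].
\]
We will often use the following observation:
\begin{equation}\label{eq:hub}
\begin{gathered}
\text{if $x$ is a contact of a chain, and each end object of the chain}\\
\text{is big or leaves $B([x],10s)$, then $[x]$ is a hub.}
\end{gathered}
\end{equation}
Indeed, follow the chain from $x$ in both directions, and stop at the first object that is big or leaves $B([x],10s)$. If both stopping objects are big we get (H1), and otherwise we get (H2).

\medskip
\textbf{Arms:} Fix an integer $J$ with $2^J\ge1000\vee(6/c_0)$. Whenever arms are used at scale $s=2^j$, we assume $R\le2^{j-J}$. Let $D_x=D_x^j$ be the union of the $(j-J)$-cube containing $x$ and its $80$ neighbors. Then $B(x,2^{j-J})\subset D_x$ and $\diam D_x\le c_0s$.

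Let $\Lambda$ be a union of $(j-J)$-cubes. An \emph{arm in $\Lambda$} is a chain starting from $o_x$, with contacts in $\Lambda\cap D_x$ and with small intermediate objects, whose last object leaves $D_x$. The last object is called the \emph{tip}. Let $\mathsf A^1_j(x)$ be the event that there is an arm in $\Z^4$. Let $\mathsf A_j^2(x)$ be the event that, for some $\Lambda$, there are two arms in $\Lambda$ whose tips are distinct and are not linked in $\Lambda\cap D_x$. For $q\in\{1,2\}$ and $0\le v\le q$, let $\mathsf A_j^{q,v}(x)$ be the event that $\mathsf A^q_j(x)$ occurs with $v$ of the tips equal to $w_1,\dots,w_v$ and the others small. Define
\[
\zeta_j^q=(s/R)^{2q}\sum_{v=0}^q\frac1{|Q_j|}\sum_{x\in Q_j}(\bar\nu^{\otimes v}\otimes\PP)\big[\mathsf A_j^{q,v}(x)\big],
\]
and let $\tilde\zeta_j^q$ be the term with $v=q$. The superscript $q$ is an index, not a power. Trivially,
\begin{equation}\label{eq:triv}
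Z_j+\zeta_j^1\le C(s/R)^2,\qquad Y_j+\zeta^2_j\le C(s/R)^4 .
\end{equation}

We say that an object \emph{passes} a finite set $I$ if it comes within distance $200s$ of every point of $I$.

\begin{lemma}\label{le:dec}
Let $\cN\subset s\Z^4$ be finite and $100s$-separated. Let $v\le2$, and let $I_1,\dots,I_v$ and $I'_1,\dots,I'_n$ be finite nonempty sets. Let $E$ be the event that all points of $\cN$ are hubs, that $w_i$ passes $I_i$ for each $i\le v$, and that $n$ distinct members of the soup pass $I_1',\dots,I_n'$ respectively. Then
\[
(\bar\nu^{\otimes v}\otimes\PP)[E]\le C\,\theta_j^{|\cN|}\prod_{i\le v}T^-(I_i)\prod_{i\le n}T^\circ(I_i'),
\]
where $C$ depends only on the sum of the cardinalities of all these sets.

Suppose that, for one $y\in\cN$, the hub condition is replaced by $\mathsf A_j^q(x)$, and that the left side is averaged over $x\in y+Q_j$. Then the bound holds with one factor $\theta_j$ replaced by $(R/s)^{2q}\zeta_j^q$. If all tips are required to be big, it holds with $\tilde\zeta_j^q$ in place of $\zeta_j^q$.
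\end{lemma}

Let $\Pi_q(R,n)$ be the probability that $q$ distinct clusters of the soup meet $B(0,R)$ and leave $B(0,n)$. Thus $\Pi(n)=\Pi_1(1/2,n)$.

\begin{lemma}\label{le:rec}
Let $j\ge j_0$, $s=2^j$ and $q\in\{1,2\}$.
\begin{enumerate}
\item[(a)] $\theta_j\le p_j+Ch_{j+5}$ and $p_{j+6}\le C\theta_j^2$.
\item[(b)] $\zeta^q_{j+4J}\le C\tilde\zeta^q_{j+2J}+C\theta_j\zeta_j^q$.
\item[(c)] $\tilde\zeta^1_j\le CZ_j$ and $\tilde\zeta_j^2\le Cs^{-4}\max_\Lambda Y(\Lambda)$, where $\Lambda$ ranges over the unions of $(j-J)$-cubes in $D_0^j$.
\item[(d)] $\Pi_q(R,s)\le C(R/s)^{2q}\zeta_j^q$.
\end{enumerate}
\end{lemma}

\section{Proof of Theorem \ref{thm:arm}}

The next proposition is the central estimate of the paper. Recall $\beta$ from \eqref{eq:beta}.

\begin{proposition}\label{pr:step}
Consider a soup of level $j_0$. Let $j\ge j_0$ and $m\ge1$ be integers with $\theta_j\le\varepsilon:=2^{-m}$, let $R\le2^{j-J}$, and put $K=j+100m$. Then
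\begin{align}
h_{K+1}-h_K&=\beta(h_K)\log2+O\big(m^C(|t|\varepsilon^3+\varepsilon^4)\big),\label{eq:stepF}\\
Y_{K+1}-Y_K&=\beta'(h_K)Y_K\log2+O\big(m^C(|t|\varepsilon^2+\varepsilon^3)\zeta_j^2\big),\label{eq:stepY}\\
Z_{K+1}-Z_K&=2\alpha h_KZ_K\log2+O\big(m^C\varepsilon^2\zeta_j^1\big).\label{eq:stepZ}
\end{align}
Moreover, for every union $\Lambda$ of $K$-cubes with $\diam\Lambda\le6\cdot2^K$,
\begin{equation}\label{eq:Yunion}
Y(\Lambda)\le|\Lambda|\big(Y_K+Cm^C\varepsilon\zeta_j^2\big).
\end{equation}
\end{proposition}

We also need two lower bounds. Like the proposition, they are proved in Section 5.

\begin{lemma}\label{le:lower}
Let $k\ge j_0$ and $R=1/2$. Then $\Pi(2^k)\ge c\alpha4^{-k}Z_k$. With probability at least $c\alpha^2h_k$, two distinct loops that meet $Q_k$ and have diameter at least $2^k$ lie in the same cluster.
\end{lemma}

Let $\varepsilon_0$ be a small universal constant, to be fixed in the next proof. Put $\kappa=10^{-3}$ and $i_0=\lceil\kappa^{-1}\log_2(1/\varepsilon_0)\rceil$. We call a soup of level $j_0$ \emph{dilute} if $h_j\vee p_j\le\varepsilon_0$ for $j_0\le j\le j_0+i_0$. We will also use the condition
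\begin{equation}\label{eq:b}
h_K\ge b/(K-j_0+1)\quad\text{for all }K\ge j_0,
\end{equation}
where $b>0$.

\begin{lemma}\label{le:flow}
Let $t\le\varepsilon_0$, and consider a dilute soup of level $j_0$.
\begin{enumerate}
\item[(a)] $\Pi_1(R,n)\le CR/n$ for $2^{j_0}\le R\le n$. In particular, all clusters are finite.
\item[(b)] If \eqref{eq:b} holds, then for $K\ge j_0+C(b)$ we have $p_K\le h_K\le\varepsilon_0$ and
\begin{equation}\label{eq:flow}
h_{K+1}-h_K=\beta(h_K)\log2+O\big(|t|h_K^{5/2}+h_K^{7/2}\big).
\end{equation}
If also $t>0$, then $h_K=t/12+O(t^{3/2})$ for $K\ge j_0+C(b,t)$.
\item[(c)] If \eqref{eq:b} holds and $R=1/2$, then for all large $K$ we have $\Pi(2^K)\le C4^{-K}Z_K$ and
\begin{equation}\label{eq:flowZ}
\log Z_{K+1}-\log Z_K=2\alpha h_K\log2+O\big(h_K^{3/2}\big).
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}[Proof assuming Proposition \ref{pr:step}]
We use the slowly varying majorant
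\[
\bar h_K=2^{-\kappa(K-j_0)}\vee\max_{j_0\le j\le K}2^{-\kappa(K-j)}(h_j\vee p_j).
\]
Since the soup is dilute, $\bar h_{j_0+i_0}\le\varepsilon_0$. Suppose that $\bar h_K\le\varepsilon_0$. Put $m=\lfloor0.9\log_2(1/\bar h_K)\rfloor$ and $j=K-100m$. The first term in the definition of $\bar h_K$ ensures that $K-j\le(K-j_0)/10$. By Lemma \ref{le:rec}(a),
\[
\theta_j\le C2^{100\kappa m}\bar h_K\le C\bar h_K^{0.91}\le2^{-m},\qquad p_{K+1}\le C\bar h_K^2\le2^{-\kappa}\bar h_K .
\]
So Proposition \ref{pr:step} applies with $\varepsilon\le2\bar h_K^{0.9}$, and we obtain
\begin{equation}\label{eq:maj}
h_{K+1}=h_K+\beta(h_K)\log2+O\big(|t|\bar h_K^{5/2}+\bar h_K^{7/2}\big),\qquad \bar h_{K+1}=(2^{-\kappa}\bar h_K)\vee h_{K+1}.
\end{equation}
The map $h\mapsto h+\beta(h)\log2$ is increasing on $[0,\varepsilon_0]$. Therefore
\[
h_{K+1}\le\varepsilon_0+\big(2t\varepsilon_0^2\log2+C|t|\varepsilon_0^{5/2}\big)-\big(24\log2-C\varepsilon_0^{1/2}\big)\varepsilon_0^3\le\varepsilon_0,
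\]
because the first bracket is at most $2\varepsilon_0^3$ for every $t\le\varepsilon_0$. By induction, $\bar h_K\le\varepsilon_0$ and \eqref{eq:maj} hold for all $K\ge j_0+i_0$. In particular $\theta_j\le C\varepsilon_0$ for all $j\ge j_0$.

We prove (b). As long as $\bar h_K\ne h_K$, the majorant decreases geometrically. By \eqref{eq:b} it therefore meets $h_K$ at some $K\in[j_0+i_0,j_0+C(b)]$. The two sequences agree from then on, since $\bar h_K=h_K$ and \eqref{eq:maj} give $h_{K+1}\ge2^{-\kappa}h_K$. This proves \eqref{eq:flow}. For $t>0$, the right side of \eqref{eq:flow} at $h_K=h$ is
\[
2h^2\log2\,\big(t-12h+O(th^{1/2}+h^{3/2})\big).
\]
It is at least $t^{3/2}h^2$ if $h\le t/12-Ct^{3/2}$, and at most $-t^{3/2}h^2$ if $t/12+Ct^{3/2}\le h\le\varepsilon_0$. Its size is always $O(th^2+h^3)$, so a step overshoots the interval between these two ranges by $O(t^3)$ at most. The last claim of (b) follows.

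We turn to (a) and (c). Let $j_1$ be the least $j\ge j_0$ with $R\le2^{j-J}$. For $j\ge j_1$, Lemma \ref{le:rec}(b),(c) gives $\zeta^1_{j+4J}\le CZ_{j+4J}+\frac12\zeta_j^1$. Also $Z_j$ is nondecreasing, and $Z_j\ge c$ because $w_1$ may hit $o_x$ directly. With \eqref{eq:triv}, we get $\zeta_j^1\le CZ_j$ for all $j\ge j_1$ if $R\ge2^{j_0}$, and for all large $j$ if $R=1/2$.

In the first case, apply \eqref{eq:stepZ} with a fixed $m$ such that $2^{-m}\asymp\varepsilon_0$. It gives $Z_{K+1}\le2Z_K$ for $K\ge j_1+C$. Hence $Z_K\le C2^K/R$, and (a) follows from Lemma \ref{le:rec}(d). In the second case, Lemma \ref{le:rec}(d) and \eqref{eq:stepZ}, with the $m$ and $j$ chosen at the start of the proof, give (c).
\end{proof}

For $\lambda\in(0,1]$ and $L\ge1$, let $\cB_L$ be an independent Poisson process of balls $B(x,L)$, with on average $\lambda L^{-4}$ balls centered at each vertex.

\begin{lemma}\label{le:init}
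For $r\ge r_0$, the process $\cL_{\ge r}$ is a dilute soup of level $\lceil\log_2r\rceil$. Every soup satisfies $h_K\ge c/K$. A soup that contains $\cB_L$ satisfies $h_K\ge c\lambda/\log(2^K/L)$ whenever $2^K\ge4L$.
\end{lemma}

\begin{proof}
Let $j_0=\lceil\log_2r\rceil\le j\le j_0+i_0$. The events defining $h_j$ and $p_j$ force two distinct objects to share a vertex of $B(0,2^{j+4})$, and all objects have diameter at least $r$. Cover this ball by $C(i_0)$ balls of radius $r$. The Mecke formula and Lemma \ref{le:test} with $s=r$, applied to each of the two objects, give
\[
h_j\vee p_j\le C(i_0)\,r^{-4}\int\capa\big(w\cap B(0,r)\big)\,\nu(dw)\le C(i_0)/\log r .
\]
For the last inequality, cover the visits of $w$ to $B(0,r)$ by successive time intervals of length $\lceil r^2\rceil$, each starting at a visit. Their number has a geometric tail, and each contributes mean capacity $O(r^2/\log r)$. This proves the first claim.

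For the third claim, let $N$ count the balls of $\cB_L$ inside $Q_K$ that meet both $w_1$ and $w_2$. The walks hitting both $B(x,L)$ and $B(x',L)$ have mass at most $CL^2(1\vee|x-x'|/L)^{-2}$. So under $\nu^{\otimes2}\otimes\PP$ we have $\int N\ge c\lambda|Q_K|$ and $\int N^2\le C\lambda|Q_K|\log(2^K/L)$. Now apply the Cauchy--Schwarz inequality. Counting the common vertices of $w_1$ and $w_2$ in $Q_K$ instead gives the second claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:arm}]
By Lemma \ref{le:init}, all of Lemma \ref{le:flow} applies to $\cL_{\ge r}$. With Lemma \ref{le:lower}, it gives $\Pi(2^K)\asymp4^{-K}Z_K$ for $R=1/2$. Since $\Pi$ is monotone, it suffices to find $\log Z_K$ by summing \eqref{eq:flowZ}.

If $\alpha\le2$, then \eqref{eq:flow} shows that $h_K$ eventually decreases to $0$. In the next two cases, constants may depend on $\alpha$ and $r$. For $\alpha<2$ we get $h_{K+1}^{-1}-h_K^{-1}=2(2-\alpha)\log2+O(h_K^{1/2})$. Thus $h_K\asymp1/K$, and then
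\[
h_K=\frac1{2(2-\alpha)K\log2}+O(K^{-3/2}),\qquad\log Z_K=\frac\alpha{2-\alpha}\log K+O(1).
\]
For $\alpha=2$ we get $h_{K+1}^{-2}-h_K^{-2}=48\log2+O(h_K^{1/2})$. Thus $h_K\asymp K^{-1/2}$, and then
\[
h_K=(48K\log2)^{-1/2}+O(K^{-3/4}),\qquad\log Z_K=\frac2{\sqrt3}\sqrt{K\log2}+O(K^{1/4}).
\]
For $t>0$, the right side of \eqref{eq:flowZ} is eventually $(t/3+O(t^{3/2}))\log2$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}

\subsection{Absence of pivotal locations}
In this subsection $0<t\le t_0$, where $t_0\le\varepsilon_0$ is a small universal constant, and $\omega=t^2/20$.

\begin{proposition}\label{pr:twoarm}
A dilute soup of level $j_0$ satisfying \eqref{eq:b} has
\[
\Pi_2(2^{j_0},n)\le C(b,t)\,(2^{j_0}/n)^{4+\omega}\quad\text{for all }n>0.
\]
\end{proposition}

\begin{proof}
Take $R=2^{j_0}$. By Lemmas \ref{le:flow}(b) and \ref{le:rec}(a), for $K\ge j_0+C(b,t)$ we have $\theta_K\le Ct$ and
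\[
\beta'(h_K)=4th_K-72h_K^2=-t^2/6+O(t^{5/2}).
\]
So Proposition \ref{pr:step} applies at all these scales with one value of $m$, for which $2^{-m}\asymp t$. We use \eqref{eq:stepY}, and we combine \eqref{eq:Yunion} with Lemma \ref{le:rec}(b),(c). After increasing $C(b,t)$, this gives for $K\ge j_0+C(b,t)$
\begin{align*}
Y_{K+1}&\le(1-t^2/10)Y_K+t^{5/2}\zeta^2_{K-100m},\\
\zeta^2_{K+3J}&\le C_1Y_K+C_1t^{1/2}\big(\zeta^2_{K-100m}+\zeta^2_{K-J}\big),
\end{align*}
with a universal constant $C_1$. For small $t_0$ we have $2^{\omega(100m+4J)}\le3/2$. Since $2^{-\omega}\ge1-t^2/20$, the two inequalities then propagate the bounds
\[
Y_K\le A2^{-\omega(K-j_0)},\qquad\zeta_K^2\le2C_1A2^{-\omega(K-j_0)}
\]
by induction on $K$. By \eqref{eq:triv}, these bounds hold at the initial scales for some $A=A(b,t)$. Lemma \ref{le:rec}(d) completes the proof.
\end{proof}

\begin{proposition}\label{pr:stable}
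There is a universal $\lambda_0>0$, and for $r\ge r_0$ there is $L_*=L_*(\alpha,r)\ge r$, with the following property. Let $\lambda\le\lambda_0$, $L\ge L_*$ and $r\le L'\le L$. Then $\cL_{\ge L'}\cup\cB_L$ is a dilute soup of some level $j_0$ with $2^{j_0}\le8L$. For $n\ge DL$, its clusters and those of $\cL_{\ge r}$ induce different partitions of $\cL_{n,D}$ with probability at most $C(\alpha,r,\lambda,D)(L/n)^\omega$.
\end{proposition}

\begin{proof}
Put $L_i=2^{-i}L$ for $0\le i\le I$, where $L_*\le L_I<2L_*$. Using independent processes of balls, define
\[
\cS_i=\cL_{\ge L'\wedge L_i}\cup\cB_{L_i}\quad(0\le i\le I),\qquad\cS_{I+1}=\cL_{\ge r}.
\]
Fix $i\le I$. We pass from either $\cS_i$ or $\cS_{i+1}$ to $\cS_i\cup\cS_{i+1}$ by letting the missing objects arrive at independent uniform times in $[0,1]$. At every time we have a soup of level $j_0$, where $4L_i<2^{j_0}\le8L_i$.

All these soups are dilute. Indeed, by Lemma \ref{le:flow}(b), we may choose $L_*$ so that $\cL_{\ge r}$ has $h_j\vee p_j\le\varepsilon_0/2$ whenever $2^j\ge L_*$. Removing loops decreases $h_j$ and $p_j$. Adding the balls increases them by at most $C$ times the probability that some ball meets $B(0,2^{j+4})$. For $j\le j_0+i_0$ this increase is at most $\varepsilon_0/2$, if $\lambda_0$ is small. By Lemma \ref{le:init}, the soups also satisfy \eqref{eq:b}, with $b=c\lambda$ when $i<I$, and with $b=c(L_*)$ when $i=I$.

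The clusters at time $1$ are finite. So if the partition of $\cL_{n,D}$ changes, then some arriving object merges two clusters that both contain a loop of $\cL_{n,D}$. Root each object at its lexicographically first vertex $x$. The two clusters meet $B(x,2^{j_0})$ and leave $B(x,c(D)(n+|x|))$. The mean number of arriving objects rooted at $x$ is at most $C(L_*)L_i^{-4}$. For $i<I$ this follows from Lemma \ref{le:test}, since arriving loops have diameter at least $L_i/2$; for $i=I$ it is trivial. By the Mecke formula and Proposition \ref{pr:twoarm}, the partition changes with probability at most
\[
C\sum_{x\in\Z^4}L_i^{-4}\Big(\frac{L_i}{n+|x|}\Big)^{4+\omega}\le C\Big(\frac{L_i}n\Big)^\omega,\qquad C=C(\alpha,r,\lambda,D).
\]
It remains to sum over $i$.
\end{proof}

\subsection{Passing to the limit}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Part (i) follows from Lemmas \ref{le:init} and \ref{le:flow}(a).

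For (ii), note that $\theta_j\to0$ when $\alpha\le2$. By Lemma \ref{le:flow}(a), for large $n$ the clusters of $\cL_{n,D}$ stay in $B(0,D'n)$ with probability at least $1-CD/D'$. Choose $s=2^j\in(n/2D,n/D]$. If one of these clusters contains two loops of $\cL_{n,D}$, then by \eqref{eq:hub} one of $C(D,D')$ given points is a hub. By Lemma \ref{le:dec}, this has probability at most $C(D,D')\theta_j$. Let $n\to\infty$ and then $D'\to\infty$.

We now prove (iii).

\emph{Convergence.} For $0<\rho'\le\rho$ and $\lambda\le\lambda_0$, keep the loops of $\LB$ of diameter at least $\rho'$. Add balls of radius $\rho$, centered at an independent Poisson process of intensity $\lambda\rho^{-4}$. Let $\mathcal P_{\rho',\rho,\lambda}$ be the resulting partition of the loops into clusters. Multiplying the centers by $n$ and rounding them gives a copy of $\cB_{\rho n}$.

Almost surely the Brownian loops are pairwise disjoint, no center is at distance exactly $\rho$ from a loop, and no two balls are tangent. So in any bounded window, the intersection graph of $n^{-1}(\cL_{\ge\rho'n}\cup\cB_{\rho n})$ agrees with the continuum one with probability tending to one. Lemma \ref{le:flow}(a) applies to this discrete soup, and hence to the continuum model:
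\begin{equation}\label{eq:ann}
\PP\big[\text{some cluster crosses the annulus }\{u\le|x|\le u'\}\big]\le Cu/u'\quad\text{for }8\rho\le u\le u'.
\end{equation}
Thus the clusters of the discrete soup converge to $\mathcal P_{\rho',\rho,\lambda}$. Let $\mathcal P_n$ be the partition of $\cL_{n,D}$ by the clusters of $\cL_{\ge r}$, carried over to $\LB_D$. For $\rho\le1/D$, Proposition \ref{pr:stable} gives
\[
\limsup_{n\to\infty}\PP\big[\mathcal P_n\ne\mathcal P_{\rho',\rho,\lambda}\text{ on }\LB_D\big]\le C(\alpha,r,\lambda,D)\rho^\omega .
\]
Hence $(\mathcal P_n)$ is a Cauchy sequence in probability. The limits for different $D$ are consistent and define a partition $\mathcal P$. For every fixed $\lambda\le\lambda_0$,
\begin{equation}\label{eq:approx}
\mathcal P_{\rho',\rho,\lambda}\to\mathcal P\quad\text{in probability on each }\LB_D,\text{ as }\rho\to0\text{ with }\rho'\le\rho .
\end{equation}
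Given $\LB$, the partitions $\mathcal P$ and $\mathcal P_{\rho',\rho,\lambda}$ are independent. So \eqref{eq:approx} forces $\mathcal P$ to be a function of $\LB$. It also shows that $\mathcal P$ does not depend on $r$, and that it commutes with isometries and dilations.

\emph{The classes.} They are bounded by Lemma \ref{le:flow}(a). By Lemmas \ref{le:lower} and \ref{le:flow}(b), some class contains two loops with positive probability. This event is translation invariant, so it has probability one.

\emph{M\"obius invariance.} It remains to treat the inversion $\Phi(x)=x/|x|^2$. We use the fact that the Brownian loop measure in $\R^d$, viewed as a measure on ranges, is invariant under $\Phi$ \cite{JL}. Fix $D$ and a large $M$, and put $\lambda=\lambda_0M^{-16}$. Consider the model with parameters $(\rho,\rho,\lambda)$ and small $\rho$. By \eqref{eq:ann}, with probability at least $1-C(D)/M$ the clusters of $\LB_D$ lie in the annulus $\{1/M\le|x|\le M\}$.

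On this annulus, $\Phi$ changes distances by a factor between $M^{-2}$ and $M^2$. So the images of the loops in these clusters have diameter at least $\rho/M^2$. The images of the balls lie in balls of radius $M^2\rho$ around the images of their centers. The images of the centers in the annulus form a Poisson process of intensity at most $\lambda\rho^{-4}M^8=\lambda_0(M^2\rho)^{-4}$, which we complete to a homogeneous process of that intensity. Thus, on the event above, two loops of $\LB_D$ in the same class of $\mathcal P_{\rho,\rho,\lambda}$ have images in the same class of the partition $\mathcal P_{\rho/M^2,M^2\rho,\lambda_0}$ of $\Phi\LB$.

Let $\rho\to0$ using \eqref{eq:approx}, then $M\to\infty$, and then $D\to\infty$. We find that $\Phi\mathcal P(\LB)$ refines $\mathcal P(\Phi\LB)$. The converse follows because $\Phi=\Phi^{-1}$.
\end{proof}

\section{Proof of Proposition \ref{pr:step}}

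Assume the hypotheses of Proposition \ref{pr:step}. Put $s=2^j$, $k=j+10m$ and $\ell=2^k$, and call the $k$-cubes \emph{blocks}. We write $A\lesssim A'$ for $A\le Cm^CA'$. Let
\[
\xi=\varepsilon\ \text{ if }X=F,\qquad\xi=\zeta_j^1\ \text{ if }X=Z,\qquad\xi=\zeta_j^2\ \text{ if }X=Y.
\]
For a finite family $S$ of disjoint sets, let $\Lambda_S$ be their union, and define
\[
\hat X(S)=\sum_{S'\subset S}(-1)^{|S\setminus S'|}X(\Lambda_{S'}),\qquad\text{so that}\qquad X(\Lambda_S)=\sum_{S'\subset S}\hat X(S').
\]
The transform $\hat f$ of any function $f$ of $S$ is defined in the same way.

Subsection 5.1 shows that the expansion in blocks can be truncated. Subsection 5.2 computes the terms of order two and three for distant blocks. Subsection 5.3 compares two consecutive scales. The terms that come from nearby blocks, which we cannot compute, cancel in this comparison.

\subsection{Truncating the expansion}

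\begin{lemma}\label{le:trunc}
Let $\Lambda$ be a union of blocks with $\diam\Lambda\le2^{j+110m}$. Let $X\in\{F,Z,Y\}$ and $0\le n\le3$. Then, with $S$ ranging over the families of blocks in $\Lambda$,
\begin{equation}\label{eq:trunc}
\Big|X(\Lambda)-\sum_{|S|\le n}\hat X(S)\Big|+\sum_{|S|=n+1}|\hat X(S)|\lesssim\varepsilon^n\xi|\Lambda| .
\end{equation}
\end{lemma}

\begin{proof}
Let $\mathbb M$ be the measure in the definition of $X$, including the normalized sum over $x$ if $X\ne F$. The \emph{terminals} are $w_1$ and $w_2$, or $w_1$ and $\{x\}$ if $X=Z$. In this proof a chain runs between the terminals, has its contacts in $\Lambda$, and may use $o_x$ if $X\ne F$.

Let $f(S)$ indicate that some chain has all contacts in $\Lambda_S$. If $X=Y$, let $f_0(S)$ indicate the same for chains that do not use $o_x$. Otherwise put $f_0=0$. Then $X(\Lambda_S)=\mathbb M[f(S)-f_0(S)]$, so we may restrict $\mathbb M$ to the event $f\ne f_0$. On this event, cut a chain at the first objects on either side of $o_x$ that leave $D_x$. For $X=Z$, where the chain may be taken to start from $o_x$, this gives $\mathsf A_j^1(x)$. For $X=Y$ we use a chain in some $\Lambda_S$ with $f(S)\ne f_0(S)$. It passes through $o_x$, and it gives $\mathsf A_j^2(x)$.

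Let $\mathrm{Err}(f)$ be the left side of \eqref{eq:trunc} with $f$ in place of $X$. We bound the integral of $\mathrm{Err}(f)$ over the event $f\ne f_0$; the same proof applies to $\mathrm{Err}(f_0)$. Let $\cG$ be the set of points of $s\Z^4$ within distance $3s$ of $\Lambda$. Then
\begin{equation}\label{eq:grid}
|\cG|\le C|\Lambda|s^{-4}\le C\varepsilon^{-440},\qquad\sum_{y'\in\cG}\phi(y-y')^2\le Cm\quad\text{for }y\in\cG .
\end{equation}

\emph{Step 1: long chains.} Go through the contacts $x'$ of a chain in order. Retain $[x']$ whenever it is at distance at least $100s$ from all points retained earlier. Call the chain \emph{long} if at least $n_0=4000$ points are retained, and let $y_1,\dots,y_{n_0}$ be the first of them. For $i\ge2$, the object just before the contact that produced $y_i$ passes $\{y_{i'},y_i\}$ for some $i'<i$. These objects are distinct. (If one of them is $o_x$, we ignore it, since then $\phi(y_i-y_{i'})\ge c$.)

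By \eqref{eq:hub}, the $y_i$ are hubs, except possibly those within distance $100s$ of $[x]$, of which there are at most $81$. Each walk passes some point of $\cG$. Apply Lemma \ref{le:dec}, and sum over all positions using \eqref{eq:grid}. This gives
\[
\mathbb M[f\ne f_0,\text{ there is a long chain}]\lesssim s^4|\cG|^4\varepsilon^{n_0-82}\xi .
\]
Since always $\mathrm{Err}(f)\le C|\cG|^4$, this event contributes $\lesssim\varepsilon^3\xi|\Lambda|$. From now on we assume that no chain is long.

\emph{Step 2: reduction to nets.} Call $S$ \emph{minimal} if $f(S)=1$ and $f$ vanishes on all proper subfamilies of $S$. A minimal family consists exactly of the blocks containing the contacts of some chain, so its size is bounded. Let $\mathcal U$ be the set of families of more than $n$ blocks that are unions of at most $n+1$ minimal families. We claim that
\begin{equation}\label{eq:bonf}
\mathrm{Err}(f)\le C|\mathcal U| .
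\end{equation}
If $\hat f(S)\ne0$, then $S$ is a union of at most $|S|$ minimal families. Otherwise $f$, restricted to subfamilies of $S$, would not depend on one of the blocks. In particular, $\mathrm{Err}(f)=0$ if all minimal families together cover at most $n$ blocks. Suppose that they cover more. Take any $S$ with $|S|\le n+1$ that is empty or has $\hat f(S)\ne0$. Enlarging it by one minimal family at a time, until it has more than $n$ blocks, produces a member of $\mathcal U$. Members of $\mathcal U$ have boundedly many subfamilies, and \eqref{eq:bonf} follows.

For $S\in\mathcal U$, choose at most $n+1$ chains whose contacts occupy exactly the blocks of $S$. If $X=Y$, add a chain through $o_x$. Start from $\{[x]\}$ if $X\ne F$, and from the empty set otherwise. Add points $[x']$, where $x'$ is a contact, for as long as the set stays $100s$-separated. We call the resulting set $\cN\subset\cG$ a \emph{net}.

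A net has bounded size. Every contact is within distance $102s$ of it, and each of its points is within distance $3s$ of a contact. Its points other than $[x]$ are hubs, by \eqref{eq:hub}. A given net arises from boundedly many $S$. Since $|S|>n$,
\begin{equation}\label{eq:alt}
|\cN|\ge n+1,\quad\text{or some point of $\cN$ is within distance $102s$ of two blocks.}
\end{equation}

\emph{Step 3: the weight of a net.} We claim that, for every set $\cN$ of bounded size,
\begin{equation}\label{eq:net}
\mathbb M[f\ne f_0,\ \cN\text{ is a net}]\le Cs^4\xi\,\varepsilon^{|\cN|-1}\sum_{\mathcal T}\prod_{\{y,y'\}\in\mathcal T}\phi(y-y')^2,
\end{equation}
where $\mathcal T$ ranges over the spanning trees on $\cN$.

Assign each contact to a nearest point of $\cN$. For an object $\gamma$, let $I_\gamma$ be the set of points to which its contacts are assigned; then $\gamma$ passes $I_\gamma$. Given a nonempty $V\subset\cN$, take a maximal run of consecutive contacts of one chain that are assigned to $V$. The two objects bordering this run are distinct. For each of them $I_\gamma$ meets $V$, and either $\gamma$ is a terminal or $I_\gamma\not\subset V$. Keep these two objects for every $V$, and keep the terminals. There are boundedly many possibilities for the resulting list of sets $I_\gamma$. For each of them, Lemma \ref{le:dec} gives the bound
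\[
Cs^4\xi\,\varepsilon^{|\cN|-1}\prod_{\text{terminals}}T^-(I_\gamma)\prod_{\text{other kept objects}}T^\circ(I_\gamma).
\]

Expand the products. Each term is a product of $\phi$ over the edges of a multigraph $H$ on $\cN$, which consists of two paths and some cycles. Regard each path as having two free ends, even if it has only one vertex. By our choice of objects, for every $V$ the number of edges leaving $V$ plus the number of free ends in $V$ is at least $4$. Hence any partition of $\cN$ into $i$ parts is crossed by at least $(4i-4)/2=2(i-1)$ edges of $H$.

Let $i(u)$ be the number of components of $\cN$ when points at distance at most $u$ are joined. Then $H$ has at least $2(i(u)-1)$ edges longer than $u$, whereas a minimal spanning tree $\mathcal T$ has exactly $i(u)-1$. Integrating against $du/u$ over $u\ge s$ gives $\prod_H\phi\le\prod_{\mathcal T}\phi^2$. This proves \eqref{eq:net}.

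Finally, sum \eqref{eq:net} over the sets satisfying \eqref{eq:alt}, using \eqref{eq:grid}. The first alternative contributes $\lesssim\varepsilon^n\xi|\Lambda|$. In the second, one point is confined to a fraction $O(s/\ell)=O(\varepsilon^{10})$ of $\cG$, so the contribution is $\lesssim\varepsilon^{10}\xi|\Lambda|$.
\end{proof}

\subsection{Distant sets}

Let $n\in\{2,3\}$, and let $U_i\subset B(x_i,\varrho)$ for $1\le i\le n$, where $\varrho\ge2^{j_0}\vee R$. Let $d_-$ and $d_+$ be the smallest and the largest distance between the points $x_i$. Put $\delta=(\varrho/d_-)^{1/2}$ and $G_{ii'}=a|x_i-x_{i'}|^{-2}$. For $n=3$, let
\[
P_1=G_{12}G_{13}G_{23}(G_{12}+G_{13}+G_{23}),\qquad P_2=G_{12}^2G_{13}^2+G_{12}^2G_{23}^2+G_{13}^2G_{23}^2 .
\]
Define
\begin{equation}\label{eq:Gamma}
\Gamma_2=2(\alpha-2)G_{12}^2,\qquad\Gamma_3=(4+2\alpha^2)P_2+(8-16\alpha)P_1,
\end{equation}
and put $\bar\Gamma_2=d_+^{-4}$ and $\bar\Gamma_3=d_-^{-4}d_+^{-4}$.

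\begin{lemma}\label{le:far}
If $\delta\le c$, then for $S=\{U_1,\dots,U_n\}$,
\begin{align*}
\hat F(S)&=\big(\Gamma_n+O(\delta\bar\Gamma_n)\big)\prod_iF(U_i),\\
\hat Y(S)&=\big(\Gamma_n+O(\delta\bar\Gamma_n)\big)\sum_iY(U_i)\prod_{i'\ne i}F(U_{i'}),\\
\hat Z(S)&=\big(\alpha G_{12}^2+O(\delta\bar\Gamma_2)\big)\big(Z(U_1)F(U_2)+F(U_1)Z(U_2)\big)\qquad(n=2).
\end{align*}
\end{lemma}

\begin{proof}
\emph{Step 1: visits and legs.} Let $U=\bigcup_iU_i$. A member of the soup is \emph{local} if it meets exactly one $U_i$. The \emph{travelers} are the walks and the loops that meet at least two of the sets. The local objects of the different sets and the travelers are independent.

A \emph{visit} to $U_i$ is a path from $U_i$ to $U_i$, possibly of length zero, that avoids $U\setminus U_i$. A \emph{leg} is a path between two different sets that avoids $U$ in between. A traveling loop splits uniquely into alternating visits and legs, and so does a walk between its first and last times in $U$. We call the sequence of sets visited its \emph{itinerary}.

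We claim that, for $v\in U_i$ and $u\in U_{i'}$ with $i\ne i'$,
\begin{equation}\label{eq:leg}
e_U(v)=(1+O(\delta))e_{U_i}(v),\qquad\sum_{\text{legs }v\to u}8^{-\text{length}}=(1+O(\delta))\,e_{U_i}(v)\,G_{ii'}\,e_{U_{i'}}(u).
\end{equation}
Let $\tilde e(v)$ be the probability that a random walk from $v$ leaves $B(x_i,\varrho/\delta)=B(x_i,\delta d_-)$ before returning to $U_i$. From the exit point, $U$ is hit with probability $O(\delta^2)$. So both $e_U(v)$ and $e_{U_i}(v)$ equal $(1+O(\delta))\tilde e(v)$. By \eqref{eq:harm}, from the exit point the random walk first enters $U_{i'}$ at $u$ with probability $(1+O(\delta))G_{ii'}e_{U_{i'}}(u)$. Paths that hit $U_i$ or the third set on the way account for a fraction $O(\delta^2)$ of this, by \eqref{eq:harm} applied twice and the triangle inequality. This proves \eqref{eq:leg}.

Let $\nu_i$ give mass $e_{U_i}(u)8^{-l}e_{U_i}(v)$ to each visit to $U_i$ of length $l$ from $u$ to $v$. Its total mass is at most $\capa(U_i)\le C\varrho^2$. Sum over the legs using \eqref{eq:leg}. For a walk with itinerary $(i_1,\dots,i_q)$, the visits are then distributed according to
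\[
(1+O(\delta))^{q}\,G_{i_1i_2}\cdots G_{i_{q-1}i_q}\ \nu_{i_1}\otimes\dots\otimes\nu_{i_q}.
\]
For a loop, rooted at a uniformly chosen visit, the same formula holds with an additional factor $G_{i_qi_1}/q$. In particular, the traveling loops have total mass $O(\delta)$. We expand their Poisson law according to their number. This writes each of our integrals as a sum over systems of itineraries. There are at most $C^q$ systems with $q$ visits in total. The number of legs equals $q$ minus the number of walks.

\emph{Step 2: one set.} Call two visits to $U_i$ \emph{joined} if a chain of local objects with contacts in $U_i$ connects them. Let $F_i^{\rm loc}$ be the mass of this event under $\nu_i^{\otimes2}\otimes\PP$. In the expansion of $F(U_i)$, the system without legs contributes $(1+O(\delta))F^{\rm loc}_i$. In any other system, some two visits to $U_i$ must be joined. Each further visit costs $C\varrho^2$ and comes with a leg, which costs $Cd_-^{-2}$. So these systems contribute at most $F_i^{\rm loc}\sum_{q\ge3}C^q\delta^{4(q-2)}$. Therefore
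\begin{equation}\label{eq:loc}
F(U_i)=(1+O(\delta))F_i^{\rm loc}.
\end{equation}
Define $Z_i^{\rm loc}$ and $Y_i^{\rm loc}$ in the same way, using visits and local objects. They also satisfy \eqref{eq:loc}. Indeed, for $Z$ some visit must be joined to $x$, and for $Y$ some two visits must become joined when $o_x$ is added.

\emph{Step 3: the function $\hat F$.} Form a multigraph on the travelers, with an edge of color $i$ between two distinct travelers if they have joined visits to $U_i$. Let $f(S')$ indicate that $w_1\conn{\Lambda_{S'}}w_2$. This happens exactly when $w_1$ and $w_2$ are connected by edges with colors in $S'$.

Suppose $\hat f(S)\ne0$. Then every color occurs on a self-avoiding path from $w_1$ to $w_2$. So every $U_i$ receives two joined visits from distinct travelers. Moreover, at least two legs start or end in $U_i$. This is clear if a traveling loop visits $U_i$. Otherwise both walks visit $U_i$, and each of them also visits another set. For if $w_1$, say, visited only $U_i$, the only self-avoiding path would be a single edge of color $i$.

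It follows that the systems with $q$ visits contribute at most
\[
C^q\,\delta^{4(q-2n)}\,\bar\Gamma_n\prod_iF_i^{\rm loc}.
\]
For $n=3$ we used here the two legs at the set opposite to the shortest side. So the systems with $q>2n$ belong to the error term.

If $q=2n$, the multigraph has exactly one edge of each color, and integrating over the visits gives $\prod_iF_i^{\rm loc}$. After summing over its itineraries, a walk that visits $\{1\}$, $\{1,2\}$ or $\{1,2,3\}$ has weight
\[
1,\qquad2G_{12},\qquad\text{or}\qquad2(G_{12}G_{13}+G_{12}G_{23}+G_{13}G_{23}).
\]
A loop that visits $\{1,2\}$ or $\{1,2,3\}$ has weight $\alpha G_{12}^2$ or $2\alpha G_{12}G_{13}G_{23}$. The table lists all the multigraphs, with their weights summed over the colorings.
\begin{center}
\begin{tabular}{lcl}
edges between $w_1$ and $w_2$&$\hat f(S)$&total weight\\\hline
two in parallel&$-1$&$4G_{12}^2$\\
two in series&$+1$&$2\alpha G_{12}^2$\\\hline
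three in parallel&$+1$&$4(P_2+2P_1)$\\
three in series&$+1$&$2\alpha^2P_2$\\
two in parallel, in series with the third (in either order)&$-1$&$8\alpha P_1$\\
two in series, in parallel with the third&$-1$&$8\alpha P_1$
\end{tabular}
\end{center}
Each weight is $O(\bar\Gamma_n)$, and the signed sums are $\Gamma_2$ and $\Gamma_3$. With \eqref{eq:loc}, this proves the formula for $\hat F$.

\emph{Step 4: the functions $\hat Y$ and $\hat Z$.} A ball $o_x$ meets at most one set $U_i$, and acts there as a local object. If adding it changes $\hat f(S)$, then two visits to $U_i$ become joined, and $\hat f(S)$ is nonzero either before or after the addition. So Step 3 applies with $Y_i^{\rm loc}$ in place of $F_i^{\rm loc}$.

For $\hat Z$, let $x\in U_1$. The integrand indicates that $x$ is connected to $w_1$ in $U$ but not in $U_1$. This requires a visit to $U_1$ joined to $x$, and two joined visits to $U_2$ by distinct travelers. With only three visits, $w_1$ visits $U_2$ alone and one loop visits both sets. This system contributes $(1+O(\delta))\alpha G_{12}^2Z_1^{\rm loc}F_2^{\rm loc}$. Each further visit costs $C\delta^4$, as before. The case $x\in U_2$ is symmetric.
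\end{proof}

\begin{proof}[Proof of Lemma \ref{le:lower}]
The preceding proof applies to any soup. Let $k\ge j_0$ be arbitrary, let $U_1=Q_k$, and let $U_2$ be a $k$-cube at distance $C2^k$ from it, with $C$ large. The mass of $\nu_2$ is at least that of the walks that hit $U_2$ and avoid $U_1$, which is at least $c4^k$.

Consider the event that there is exactly one traveling loop, that it visits each set once, and that $x$ is joined to its visit to $U_1$. Summed over $x\in U_1$, its probability is at least $c\alpha G_{12}^24^kZ(U_1)$. Dividing by $|Q_k|$ gives the first claim. Similarly, consider the event that there are exactly two traveling loops, that each visits each set once, and that their visits to $U_1$ are joined. Its probability is at least $c\alpha^2G_{12}^416^kF(U_1)\ge c\alpha^2h_k$.
\end{proof}

\subsection{Comparing two consecutive scales}

\begin{proof}[Proof of Proposition \ref{pr:step}]
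Lemma \ref{le:trunc} with $n=0$ and $n=1$ gives
\begin{equation}\label{eq:first}
X(\Lambda)\lesssim\xi|\Lambda|,\qquad\big|X(\Lambda)/|\Lambda|-X_k\big|\lesssim\varepsilon\xi
\end{equation}
for all $\Lambda$ allowed there. In particular $|X_K-X_k|\lesssim\varepsilon\xi$, and \eqref{eq:Yunion} follows.

Put $N=2^{K-k}=\varepsilon^{-90}$. For $\mathbf x=(x_2,\dots,x_n)$ with distinct nonzero entries in $\Z^4$, and $x_1=0$, define
\[
\psi_X(\mathbf x)=\ell^{-4}\hat X\big(\{\ell x_i+Q_k:1\le i\le n\}\big).
\]
From now on $d_\pm$ and $\Gamma_n$ refer to the points $x_i$. Let $W(\mathbf x)=\prod_{i=1}^4(1-l_i)_+$, where $l_1,\dots,l_4$ are the side lengths of the smallest axis-parallel box containing $x_1,\dots,x_n$. The number of translates of these points that lie in $[0,N)^4$ is $N^4W(\mathbf x/N)$. Put
\[
\Delta(\mathbf x)=W\Big(\frac{\mathbf x}{2N}\Big)-W\Big(\frac{\mathbf x}N\Big),\qquad\Sigma_n=\frac1{n!}\sum_{\mathbf x}\psi_X(\mathbf x)\Delta(\mathbf x).
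\]
Lemma \ref{le:trunc}, applied to $Q_K$ and $Q_{K+1}$, gives
\begin{equation}\label{eq:diff}
|X_{K+1}-X_K-\Sigma_2|\lesssim\varepsilon^2\xi,\qquad|X_{K+1}-X_K-\Sigma_2-\Sigma_3|\lesssim\varepsilon^3\xi .
\end{equation}
The function $\Delta$ is $C/N$-Lipschitz, and it satisfies
\begin{equation}\label{eq:Delta}
0\le\Delta(\mathbf x)\le C\frac{d_+}N\mathbf 1_{d_+\le4N},\qquad\int_0^\infty\Delta(u\mathbf x)\frac{du}u=\log2 .
\end{equation}
The last identity is Frullani's integral. Write $X^{(n)}=F_k^n$ if $X=F$, and $X^{(n)}=nF_k^{n-1}Y_k$ if $X=Y$. By \eqref{eq:first}, $X^{(n)}\lesssim\varepsilon^{n-1}\xi$.

\emph{Pairs.} For $X\in\{F,Y\}$, Lemma \ref{le:far} and \eqref{eq:first} give
\[
\big|\psi_X(x)-2ta^2X^{(2)}|x|^{-4}\big|\lesssim\xi|x|^{-9/2}\quad\text{for all }x\ne0 .
\]
For $X=Z$ the same holds with main term $2\alpha a^2F_kZ_k|x|^{-4}$. By \eqref{eq:Delta}, we have $\sum_x|x|^{-9/2}\Delta(x)\le CN^{-1/2}$ and $\sum_x|x|^{-4}\Delta(x)=2\pi^2\log2+O(N^{-1/2})$. So, up to an error $\lesssim\varepsilon^3\xi$,
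\begin{equation}\label{eq:S2}
\Sigma_2=2t\pi^2a^2X^{(2)}\log2\quad(X=F,Y),\qquad\Sigma_2=2\alpha h_kZ_k\log2\quad(X=Z).
\end{equation}
With \eqref{eq:diff} and \eqref{eq:first}, this proves \eqref{eq:stepZ}. From now on $X\in\{F,Y\}$.

\emph{Triples with a close pair.} Put $\rho=N^{1/10}$. Let $B_1,B_2$ be the closest two of three blocks $B_1,B_2,B_3$, and let $\ell u$ be their displacement, so that $|u|=d_-$. We have
\[
\hat X(\{B_1,B_2,B_3\})=\hat X(\{B_1\cup B_2,B_3\})-\hat X(\{B_1,B_3\})-\hat X(\{B_2,B_3\}).
\]
If $d_+\ge Cd_-$, we apply Lemma \ref{le:far} with $n=2$ to the three terms, using the same two centers. This gives
\begin{equation}\label{eq:close}
|\psi_X(\mathbf x)|\lesssim d_+^{-4}\Big(|t|\chi(u)+\xi(d_-/d_+)^{1/2}\Big),\qquad\chi(u):=\varepsilon|\psi_X(u)|+\xi|\psi_F(u)| .
\end{equation}
The bound also holds if $d_+<Cd_-$: use Lemma \ref{le:far} with $n=3$ when $d_-$ is large, and \eqref{eq:first} when it is bounded. By Lemma \ref{le:trunc} with $n=1$ and translation invariance, $\sum_{0<|u|\le\rho}\chi(u)\lesssim\varepsilon^2\xi$. By \eqref{eq:Delta} and \eqref{eq:close}, the triples with $d_-\le\rho$ therefore contribute to $\Sigma_3$ an amount
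\[
\lesssim|t|\varepsilon^2\xi+\rho^{9/2}N^{-1/2}\xi\le(|t|\varepsilon^2+\varepsilon^3)\xi .
\]

\emph{The other triples.} For $d_->\rho$, Lemma \ref{le:far} gives $|\psi_X-\Gamma_3X^{(3)}|\lesssim\xi d_-^{-9/2}d_+^{-4}$. Here we may assume that $m$ is large, since for bounded $m$ the proposition follows from \eqref{eq:first}. Summed against $\Delta$, this error is $\lesssim\rho^{-1/2}\xi\le\varepsilon^3\xi$. Replacing $\alpha$ by $2$ changes $\Gamma_3$ by $O(|t|d_-^{-4}d_+^{-4})$, which contributes $\lesssim|t|\varepsilon^2\xi$.

At $\alpha=2$ we have $\Gamma_3=12(P_2-2P_1)$. Let $A_1,A_2,A_3$ be the squared side lengths of the triangle with vertices $0,x,y$. Heron's formula says that
\[
A_1^2+A_2^2+A_3^2-2(A_1A_2+A_1A_3+A_2A_3)=-16\,\mathrm{Area}^2=-4\big(|x|^2|y|^2-(x\cdot y)^2\big).
\]
Multiplying the left side by $a^4(A_1A_2A_3)^{-2}$ gives $P_2-2P_1$. So at $\alpha=2$,
\[
\Gamma_3=-48a^4\mathcal H(x,y),\qquad\mathcal H(x,y):=\frac{|x|^2|y|^2-(x\cdot y)^2}{|x|^4|y|^4|x-y|^4}.
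\]
We have $0\le\mathcal H\le Cd_-^{-2}d_+^{-6}$ and $|\nabla\mathcal H|\le Cd_-^{-5}d_+^{-4}$. Hence the sum of $\mathcal H\Delta$ over $\{d_->\rho\}$ differs by $O(1/\rho)$ from its integral over all of $\R^4\times\R^4$. The function $\mathcal H$ is rotation invariant and homogeneous of degree $-8$. By \eqref{eq:Delta}, the integral therefore equals $2\pi^2\log2\int\mathcal H(e,y)\,dy$, where $e$ is a unit vector. In polar coordinates,
\[
\int_{\R^4}\mathcal H(e,y)\,dy=4\pi\int_0^\infty\!\!\int_0^\pi\frac{u\sin^4\vartheta\,d\vartheta\,du}{(1-2u\cos\vartheta+u^2)^2}
=4\pi\cdot\frac{3\pi}8\int_0^\infty\frac{u\,du}{(1\vee u)^4}=\frac{3\pi^2}2 .
\]
The inner integral was evaluated by Newton's theorem on the potential of a sphere in $\R^6$. Altogether,
\begin{equation}\label{eq:S3}
\big|\Sigma_3+24\pi^4a^4X^{(3)}\log2\big|\lesssim(|t|\varepsilon^2+\varepsilon^3)\xi .
\end{equation}

Insert \eqref{eq:S2} and \eqref{eq:S3} into \eqref{eq:diff}. By \eqref{eq:first}, replacing $F_k,Y_k$ by $F_K,Y_K$ causes an error $\lesssim(|t|\varepsilon^2+\varepsilon^3)\xi$. Since $h_K=\pi^2a^2F_K$, we obtain \eqref{eq:stepF} and \eqref{eq:stepY}.
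\end{proof}

\appendix
\section{Proofs of technical lemmas}

\begin{proof}[Proof of Lemma \ref{le:test}]
Cut the domain of each test of the first kind into boundedly many pieces of diameter at most $c_0s$, and use a union bound. We may then assume that all tests are of the second kind. Let $A_1,\dots,A_n$ be their domains, and pick $a_i\in A_i$.

A \emph{passage} at $A_i$ starts when the path is in $A_i$ for the first time since it was outside $B(a_i,s/3)$. It ends at the next exit from this ball. For a walk, or for a loop of diameter at least $s$, the trace on $A_i$ is the union of the traces of finitely many passages. So if the path passes the test, then so does one of its passages. Call such a passage good.

Let $c_0$ be small. By \eqref{eq:harm}, a random walk from $v\notin B(a_i,s/3)$ hits $A_i$ with probability at most $1/2$. Summing a geometric series, its mean number of passages starting at $u\in A_i$ is at most $C|v-a_i|^{-2}e_{A_i}(u)$. Under $\nu$, the corresponding bound is $Ce_{A_i}(u)$. After a passage, the path never returns with probability at least $1/2$. Hence
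\[
\sum_ue_{A_i}(u)P^u[\text{the first passage is good}]\le2s^2\,\bar\nu[w\text{ passes test }i].
\]
The first inequality of the lemma now follows from the strong Markov property, by summing over the order of the good passages.

For the second, root the loop at the starting point $u$ of a good passage at $A_1$. A loop of length $l$ has mass at most $8^{-l}$. So it suffices to sum over $u$ the expected number of ways in which a random walk from $u$ can do the following: make a good first passage, then make good passages at the other domains in some order, and then start a passage at $u$. The estimates above bound this sum by $CT^\circ(I)\sigma$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{le:dec}]
Discard every $I_i'$ of diameter at most $500s$, since $T^\circ(I_i')\ge c$ for these. The remaining sets can be passed only by big loops. We take a union bound over boundedly many patterns. A pattern specifies the type of each hub and the number of big tips. It also specifies which of the big objects involved coincide with each other or with a walk. By the Mecke formula, we may integrate each of the distinct big loops against $\alpha\mu$. We condition on the small members of the soup.

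Fix all but one of the big objects, say $\gamma$. Then every condition on $\gamma$ is a test.
\begin{itemize}
\item At a hub of type (H1), $\gamma$ must hit the set of vertices in the cube that lie on its partner or on a small object linked to its partner.
\item If $\gamma$ is a tip, the condition is a union of conditions of the form ``$\gamma$ hits $A'$ and avoids $A''$'', with $A',A''\subset D_x$.
\item Passing a point $y'$ means hitting $B(y',200s)$.
\end{itemize}
Among the tests in the last item, keep a maximal family whose centers are at distance at least $500s$ from each other and from the centers of the other tests of $\gamma$. Now Lemma \ref{le:test} and \eqref{eq:Tmon} apply. They replace $\gamma$, in each of its tests, by a separate walk integrated against $\bar\nu$. The price is the factor $CT^-(I_i)$ or $CT^\circ(I_i')$ attached to $\gamma$, or $C$ if there is none.

By Fubini's theorem, we can do this for every big object in turn. Each test in the last item then contributes a constant. What remains is one factor for each $y\in\cN$, which depends only on the small objects that meet $B(y,32s)$. These factors are independent. For a hub, the mean of the factor is at most $\theta_j$. For the arm event, its mean averaged over $x$ is one of the terms in the definition of $(R/s)^{2q}\zeta_j^q$.
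\end{proof}

\begin{proof}[Proof of Lemma \ref{le:rec}]
(a) The first bound holds because $[-16s,16s)^4$ is a translate of $Q_{j+5}$. For the second, put $s'=64s$ and suppose that (H2) holds at the origin at scale $s'$. Take a chain as in (H2) whose first object meets $B(0,2s')$ and whose last object leaves $B(0,10s')$. It has a contact with norm in $[4s',5s']$ and another with norm in $[7s',8s']$. By \eqref{eq:hub}, these give two hubs at scale $s$, at distance at least $100s$ from each other. Apply Lemma \ref{le:dec} to each of the boundedly many possible pairs.

(b) Put $j_1=j+2J$ and $j_2=j+4J$, and suppose that $\mathsf A^{q,v}_{j_2}(x)$ occurs. We will shorten its arms to obtain arms at smaller scales. When $q=2$, the new tips are automatically distinct and not linked, since otherwise the old tips would be linked. In particular, cutting each arm at its first object that leaves $D_x^j$ shows that $\mathsf A_j^q(x)$ occurs.

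Suppose first that each arm reaches an object of diameter at least $2^{j_1}$ while all its contacts are still in $D_x^{j_1}$. Then $\mathsf A_{j_1}^q(x)$ occurs with big tips. Otherwise, some arm has a contact in $B(x,2^{j_1+1})\setminus D_x^{j_1}$, because its tip leaves $D_x^{j_2}$. This contact is at distance at least $1000s$ from $x$, and by \eqref{eq:hub} it gives a hub at scale $s$. There are boundedly many positions for this hub. In both cases, each walk passes one of boundedly many points. Lemma \ref{le:dec}, at scale $2^{j_1}$ in the first case and at scale $s$ in the second, gives the two terms.

(c) Split the sum over $x\in Q_j$ according to the $(j-J)$-cube that contains $x$, and note that $D_x$ depends only on this cube. For $q=1$, each part is at most $s^{-4}Z(D_x)\le Z_j$. For $q=2$, also fix the set $\Lambda\cap D_x$, for which there are boundedly many choices. By Lemma \ref{le:test}, with probability at least $c$ no big loop meets $D_x$, independently of the small objects. On this event, $\mathsf A^{2,2}_j(x)$ implies that the two walks are connected in $\Lambda\cap D_x$ after $o_x$ is added, but not before.

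(d) If $q$ distinct clusters meet $o_x$ and leave $B(x,s)$, then $\mathsf A_j^q(x)$ occurs with $\Lambda=\Z^4$. Average over $x\in Q_j$ and apply Lemma \ref{le:dec} with $v=0$.
\end{proof}

\end{document}
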